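# Odd zeta values beyond the square-root bound: linear independence in short intervals, real and $p$-adic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $1,\zeta(3),\zeta(5),\dots,\zeta(s)$ span a $\mathbb Q$-vector space of dimension $\gg (s/\log s)^{2/3}$, and that the same holds for the $p$-adic zeta values at every prime $p$. The best previous bounds had order $\sqrt{s/\log s}$ in the real case and $\log s$ in the $p$-adic case. We also prove that, for large $s$, the interval $(s-Cs^{2/3}(\log s)^{1/3},\,s]$ contains many odd $k$ with $\zeta(k)$ irrational, and likewise for $\zeta_p(k)$.

## 1. Introduction

Let $\omega$ be the Teichmüller character, extended to $\mathbb Q_p^\times$ as in [Bel]. Put $q_p=p$ for odd $p$ and $q_2=4$. For $k\ge2$, let $\zeta_p(k)=L_p(k,\omega^{1-k})$ be the Kubota–Leopoldt zeta value, which vanishes for even $k$. For odd $s$, put
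$$d(s)=\dim_{\mathbb Q}\langle 1,\zeta(3),\zeta(5),\dots,\zeta(s)\rangle,\qquad d_p(s)=\dim_{\mathbb Q}\langle 1,\zeta_p(3),\zeta_p(5),\dots,\zeta_p(s)\rangle .$$

### Previous results

**Real values.** Ball and Rivoal [BR] proved $d(s)\gg\log s$. The best known bound is Fischler's [F], namely $d(s)\ge0.21\sqrt{s/\log s}$ for large $s$. Even for the number of irrational values, the known bounds are $o(\sqrt s)$. After [FSZ] and [LY], the record is $2.78\sqrt{s\log\log s/\log s}$, due to Fischler, Lai, Sprang and Zudilin [FLSZ].

**$p$-adic values.** Sprang [S] proved $d_p(s)\gg\log s$, and Lai [L2] improved the constant. Lai and Sprang [LS] proved that $\gg_p\sqrt{s/\log s}$ of these values are irrational. To my knowledge, the $p$-adic analogue of Fischler's theorem was open.

**Intervals.** Zudilin [Z] proved that for every odd $a\ge1$ one of $\zeta(a+2),\zeta(a+4),\dots,\zeta(8a-1)$ is irrational. Lai [L1] proved an analogue for $\zeta_2$ with the interval $[a+3,3a+5]$. Davidson [Da] treats particular windows, such as $\{15,17,\dots,41\}$. I know of no earlier result for intervals $[s-o(s),s]$.

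### New results

**Theorem 1.** Let $(\xi_k)_{k\ge2}$ be one of the following sequences.

* **(a)** $\xi_k=\zeta(k)$ for odd $k$, and $\xi_k=0$ for even $k$. More generally, for a real Dirichlet character $\chi$, take $\xi_k=L(k,\chi)$ if $(-1)^k=-\chi(-1)$, and $\xi_k=0$ otherwise.
* **(b)** $\xi_k=\zeta_p(k)$, for any prime $p$.
* **(c)** $\xi_k=\omega(x)^{1-k}\zeta_p(k,x)$, where $\zeta_p(k,x)$ is the $p$-adic Hurwitz zeta function, $x\in\mathbb Q$ and $|x|_p\ge q_p$.

There is an effective constant $C$, depending only on the sequence, such that for all integers $s\ge3$ and $w$ with $Cs^{2/3}(\log s)^{1/3}\le w<s$,
$$\dim_{\mathbb Q}\big\langle 1,\ \xi_k\ (s-w<k\le s)\big\rangle\ \ge\ \frac{w}{C\,s^{1/3}(\log s)^{2/3}} .$$

The largest and smallest values of $w$ give the following two statements.

**Corollary 2.** We have $d(s)\gg(s/\log s)^{2/3}$, and $d_p(s)\gg_p(s/\log s)^{2/3}$ for every prime $p$.

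**Corollary 3.** For large $s$, at least $(s/\log s)^{1/3}-1$ of the numbers $\zeta(k)$ with $k$ odd and $s-Cs^{2/3}(\log s)^{1/3}<k\le s$ are irrational. They can be chosen linearly independent together with $1$. The same holds for $\zeta_p(k)$, with $C$ depending on $p$.

The expected equalities $d(s)=d_p(s)=(s+1)/2$ remain open.

### Method and credits

Bel [Bel] observes that one formal Laurent series $\Theta$ underlies both the complex and the $p$-adic Hurwitz zeta function. Algebraic facts about Padé approximation can therefore be proved by complex analysis and then used $p$-adically. He obtains independent linear forms by counting the orders of a determinant at $z=0,1,\infty$. In a similar spirit, Section 4 proves one non-vanishing statement that serves every place.

We combine it with an interpolation determinant in the sense of Laurent [La]. Several other ingredients have earlier sources.

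* The use of many derivatives, and denominators of size $s^{O(D)}$ rather than $e^{sD}$, come from Fischler [F].
* Dilations $t\mapsto bt$ underlie the elimination method of [FSZ].
* The use of Fuchs' relation as a zero estimate goes back to Chudnovsky and to Bertrand and Beukers [BB].

The new point is to give every derivative of every dilate its own polynomial coefficient. This supplies enough unknowns to remove both the poles and the irrational parts of an auxiliary function by linear conditions of small height. No linear independence criterion is needed.

## 2. A general theorem

Fix an integer $q\ge1$ and a finite sum
$$\rho(t)=\sum_{x\in\frac1q\mathbb Z}\frac{c_x}{t-x},\qquad c_x\in\mathbb Q .$$
Assume that the residues in at least one class modulo $\mathbb Z$ have nonzero sum. Equivalently,
$$\gamma(k):=\sum_x c_xe^{2\pi i kx}\quad\text{is not identically zero for }k\in\mathbb Z. \tag{1}$$
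Let $f(t)=\sum_{k\ge0}f_kt^k\in\mathbb K[[t]]$ satisfy
$$f(t+1)-f(t)=\rho(t) \tag{2}$$
in one of the following two settings.

* **Case $(\infty)$.** Here $\mathbb K=\mathbb R$, and $f$ is the Taylor series at $0$ of a meromorphic function on $\mathbb C$. Its poles are simple and lie in $\frac1q\mathbb Z$. For each $\varepsilon>0$, we have $f(t)=O_\varepsilon((1+|t|)^2)$ at distance at least $\varepsilon$ from $\frac1q\mathbb Z$.
* **Case $(p)$.** Here $\mathbb K=\mathbb Q_p$, we have $|f_k|_p=O(R^{-k})$ for some $R>1$, and (2) holds for $|t|_p\le1$.

**Theorem 4.** There is an effective constant $C$, depending only on $q$ and, in case $(p)$, on $p$ and $R$, with the following property. For all integers $s\ge2$ and $w$ with $Cs^{2/3}(\log s)^{1/3}\le w\le s$,
$$\dim_{\mathbb Q}\big\langle 1,\ f_k\ (s-w<k\le s)\big\rangle\ \ge\ \frac{w}{C\,s^{1/3}(\log s)^{2/3}} .$$

**Proof that Theorem 4 implies Theorem 1.** It suffices to find $f$ such that, for every $k\ge1$, $f_k$ is $\xi_{k+1}$ times a nonzero rational number. We then apply Theorem 4 with $s-1$ in place of $s$.

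(a) Let $q$ be the modulus of $\chi$, with $q=1$ and $\chi=1$ for $\zeta$. Put
$$f(t)=\frac12\sum_{j\ge1}\chi(j)\left[\Big(\frac1{j+qt}-\frac1j\Big)+\chi(-1)\Big(\frac1{j-qt}-\frac1j\Big)\right].$$
Then $f_k=\frac12\big((-1)^k+\chi(-1)\big)q^kL(k+1,\chi)$ for $k\ge1$. The growth condition follows by splitting the sum at $j=2q|t|$. Telescoping gives (2) with
$$\rho(t)=-\frac12\sum_{j=1}^{q}\frac{\chi(j)}{qt+j}-\frac12\sum_{j=0}^{q-1}\frac{\chi(j)}{qt+j}.$$
The residues in the class of $-1/q$ sum to $-1/q$, so (1) holds.

(b), (c) We use the following standard facts about Diamond's digamma function $\psi_p$ (see [Di] and [Co, Chapter 11]). The function $\psi_p(z)-\log_pz$ is a power series in $1/z$ with rational coefficients, convergent for $|z|_p>1$. In that domain, $\psi_p(z+1)-\psi_p(z)=1/z$. For $x\in\mathbb Q_p$ with $|x|_p\ge q_p$, and for $|t|_p<|x|_p$,
$$\psi_p(x+t)=\psi_p(x)+\sum_{k\ge1}(-1)^{k+1}\omega(x)^{-k}\zeta_p(k+1,x)\,t^k .$$
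Finally, for $k\ge2$,
$$q_p^{\,k}\zeta_p(k)=\sum_{1\le j\le q_p,\ p\nmid j}\omega(j/q_p)^{1-k}\zeta_p(k,j/q_p).$$
For (c), take $f(t)=\psi_p(x+t)$. For (b), take the sum of these functions over the points $x=j/q_p$ above. All residues of $\rho$ equal $1$, so (1) holds, and we may take $R=2$. ∎

### The main inequality

Fix $s\ge2$ and $1\le w\le s$. Let $d$ be the dimension in Theorem 4, and put $T=\lceil w/2\rceil$. For an integer $B\ge1$, put
$$\nu=dT+q(s+1)\frac{B(B+1)}2 .$$

**Proposition 5.** For every $B\ge1$,
$$BT^3\le C_1\,\nu^2\log s .$$
The effective constant $C_1$ is absolute in case $(\infty)$, and depends only on $p$ and $R$ in case $(p)$.

**Proof that Proposition 5 implies Theorem 4.** Take $B=\lceil\sqrt{dT/s}\,\rceil$. Then $dT\le sB^2$, so $\nu\le3qsB^2$. With $C_2=(9q^2C_1)^{1/3}$, the proposition gives
$$B\ge\frac{T}{C_2\,s^{2/3}(\log s)^{1/3}} .$$
If $w\ge4C_2s^{2/3}(\log s)^{1/3}$, then $B\ge2$. Hence $dT/s>(B-1)^2\ge B^2/4$, and
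$$d\ge\frac{sB^2}{4T}\ge\frac{w}{8C_2^2\,s^{1/3}(\log s)^{2/3}} .$$
Take $C=\max(4C_2,8C_2^2)$. ∎

The rest of the paper proves Proposition 5.

## 3. The linear forms

From now on $f,s,w,B$ are fixed, and $n$ is an integer tending to infinity. Constants implied by $O$ and $o$ may depend on the fixed data. Put
$$N=4n,\qquad M=nT,\qquad D=\Big\lceil\frac{3N\nu}{BT}\Big\rceil .$$
Since $\nu\ge qTB^2/2$, we have $D\ge qBN$.

Put $a=s-w+1$. The following indices always have these ranges:
$$1\le b\le B,\qquad a\le h<a+T,\qquad 0\le r<T,\qquad 0\le m<n,\qquad 0\le\alpha<d .$$
In particular, $h\ge1$ and $a\le h+r\le s$.

Choose a basis $\theta_0=1,\theta_1,\dots,\theta_{d-1}$ of $\langle1,f_a,\dots,f_s\rangle$, and write
$$\sum_{k=a}^sf_kt^k=\sum_\alpha\theta_\alpha\, g_\alpha(t),\qquad g_\alpha\in\mathbb Q[t].$$
Let $\partial_h=\frac{(-1)^h}{h!}\big(\frac{d}{dt}\big)^h$. Define
$$f_{b,h}(t)=\partial_h\big(f(bt)\big),\qquad g_{\alpha,b,h}(t)=\partial_h\big(g_\alpha(bt)\big).$$
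Then
$$f_{b,h}(u)\equiv\sum_\alpha\theta_\alpha\, g_{\alpha,b,h}(u)\pmod{u^T}. \tag{3}$$
Also define
$$\rho_b(t)=\sum_{j=0}^{b-1}\rho(bt+j)=\sum_{x\in\frac1{qb}\mathbb Z}\frac{c_{b,x}}{t-x},\qquad \rho_{b,h}(t)=\partial_h\rho_b(t)=\sum_x\frac{c_{b,x}}{(t-x)^{h+1}} .$$
By (2),
$$f_{b,h}(m+u)=f_{b,h}(u)+\sum_{l=0}^{m-1}\rho_{b,h}(u+l). \tag{4}$$

Let $E$ be the $\mathbb Q$-vector space of tuples $P=(P_0,(P_{b,h}))$ of polynomials of degree less than $D$. To $P\in E\otimes\mathbb K$ we attach the function
$$F_P(t)=P_0(t)+\sum_{b,h}P_{b,h}(t)f_{b,h}(t).$$

We now define linear forms on $E$, all with rational coefficients. The symbol $[u^r]$ denotes the coefficient of $u^r$. Let $X_b=\frac1{qb}\mathbb Z\cap[-N,N)$. Put
$$\Pi_{b,x,j}(P)=\sum_{h\ge j}\frac{P_{b,h}^{(h-j)}(x)}{(h-j)!}\qquad(x\in X_b,\ 0\le j\le s), \tag{5}$$
$$A_{\alpha,m,r}(P)=[u^r]\sum_{b,h}P_{b,h}(m+u)\,g_{\alpha,b,h}(u)\qquad(\alpha\ge1), \tag{6}$$
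$$A_{0,m,r}(P)=[u^r]\Big(P_0(m+u)+\sum_{b,h}P_{b,h}(m+u)\Big(g_{0,b,h}(u)+\sum_{l=0}^{m-1}\rho_{b,h}(u+l)\Big)\Big). \tag{7}$$
In (7), rational functions are expanded **at infinity**, in $\mathbb Q((1/u))$, so only their polynomial parts contribute.

We call the forms (5) and (6) the *constraints*. There are $M$ forms (7). The total number of forms is
$$dnT+2Nq(s+1)\frac{B(B+1)}2\le2N\nu. \tag{8}$$

**Lemma 6.** Let $n$ be large, and suppose that all constraints vanish at $P\in E\otimes\mathbb K$. In case $(\infty)$, $F_P$ is holomorphic for $|t|<N$. In both cases, the $r$-th Taylor coefficient of $F_P$ at $m$ equals $A_{0,m,r}(P)$.

*Proof.* The number $\Pi_{b,x,j}(P)$ is the coefficient of $(t-x)^{-j-1}$ in
$$\sum_hP_{b,h}(t)(t-x)^{-h-1}.$$
This sum is therefore a polynomial for every $x\in X_b$.

If $f(bt)$ has polar part $c/(t-x)$ at $x$, then $f_{b,h}$ has polar part $c/(t-x)^{h+1}$ there. This proves the first assertion.

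For large $n$ and $0\le l<m$, all poles of $\rho_b(t-m+l)$ lie in $X_b$. Hence $\sum_hP_{b,h}(m+u)\rho_{b,h}(u+l)$ is a polynomial, and its expansions at $0$ and at infinity agree. By (3) and (4), the Taylor coefficient in question is $\sum_\alpha\theta_\alpha A_{\alpha,m,r}(P)=A_{0,m,r}(P)$. ∎

## 4. Non-vanishing

The next statement concerns only rational numbers, so its complex-analytic proof also serves case $(p)$.

**Proposition 7.** For large $n$, the $M$ forms $A_{0,m,r}$ are linearly independent modulo the span of the constraints.

*Proof.* Suppose that
$$\sum_{\alpha,m,r}\lambda_{\alpha,m,r}A_{\alpha,m,r}+\sum_{b,x,j}\mu_{b,x,j}\Pi_{b,x,j}=0 \tag{9}$$
on $E$, with some $\lambda_{0,m,r}\ne0$. We shall construct $BT$ independent functions vanishing to order at least $D$, and show that this is too much vanishing.

**Step 1. The formal series $\Theta$.** Consider the Borel transform
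$$\mathcal B\Big(\sum_{k\ge0}a_ku^{-k-1}\Big)=\sum_{k\ge0}a_k\frac{y^k}{k!}.$$
It is a bijection $u^{-1}\mathbb Q[[1/u]]\to\mathbb Q[[y]]$, and it satisfies
$$\mathcal B\big((u-x)^{-h-1}\big)=\frac{y^he^{xy}}{h!},\qquad \mathcal B\big(G(u+1)\big)=e^{-y}\,\mathcal B(G).$$
Put $\beta_b(y)=\sum_xc_{b,x}e^{xy}$. Since $h\ge1$, we can define $\Theta_{b,h}\in u^{-1}\mathbb Q[[1/u]]$ by
$$\mathcal B(\Theta_{b,h})=\frac{y^h\beta_b(y)}{h!\,(e^{-y}-1)} .$$
Then $\Theta_{b,h}(u+1)-\Theta_{b,h}(u)=\rho_{b,h}(u)$. The sum over $l$ in (7) therefore equals $\Theta_{b,h}(m+u)-\Theta_{b,h}(u)$.

Taking polynomial parts commutes with translation, so
$$A_{0,m,r}(P)=[u^r]\Big(\widetilde P_0(m+u)+\sum_{b,h}P_{b,h}(m+u)\big(g_{0,b,h}(u)-\Theta_{b,h}(u)\big)\Big). \tag{10}$$
Here $\widetilde P_0$ is $P_0$ plus the polynomial part of $\sum_{b,h}P_{b,h}\Theta_{b,h}$. That polynomial part has degree less than $D$. Thus, for any choice of the $P_{b,h}$, we may choose $P_0$ so that $\widetilde P_0=0$.

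**Step 2. Functions with a zero of high order.** Fix $(b,h)$. Put $G_0=g_{0,b,h}-\Theta_{b,h}$, and $G_\alpha=g_{\alpha,b,h}$ for $\alpha\ge1$. Define
$$Y_{\alpha,r}(y)=\sum_{k\ge0}\frac{y^k}{k!}\,[u^{r-k}]G_\alpha(u),$$
$$S_{b,h}(y)=\sum_{\alpha,m,r}\lambda_{\alpha,m,r}\,e^{my}Y_{\alpha,r}(y)+\sum_{x\in X_b}\sum_{j=0}^h\mu_{b,x,j}\,e^{xy}\frac{y^{h-j}}{(h-j)!}.$$
For $0\le k<D$, evaluate (9) at the tuple with $P_{b,h}=t^k$, all other $P_{b',h'}=0$, and $\widetilde P_0=0$. By (5), (6) and (10), the result is the coefficient of $y^k/k!$ in $S_{b,h}$. Hence
$$S_{b,h}(y)=O(y^D). \tag{11}$$

With $'=d/dy$, the definitions give
$$Y_{\alpha,r}'=Y_{\alpha,r-1}\ \ (r\ge1),\qquad Y_{\alpha,0}'=0\ \ (\alpha\ge1),\qquad Y_{0,0}'=\frac{y^h\beta_b(y)}{h!\,(1-e^{-y})}. \tag{12}$$
In particular, all these series converge for $|y|<2\pi$.

**Step 3. The $BT$ functions $S_{b,h}$ are linearly independent over $\mathbb C$.** Suppose that $\sum\sigma_{b,h}S_{b,h}=0$, and put
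$$\varphi(y)=\sum_{b,h}\sigma_{b,h}\frac{y^h\beta_b(y)}{h!\,(1-e^{-y})}.$$
By (12), $\sum\sigma_{b,h}S_{b,h}$ is an entire function plus
$$\sum_{m,r}\lambda_{0,m,r}\,e^{my}\int_0^y\frac{(y-v)^r}{r!}\varphi(v)\,dv .$$
The function $\varphi$ has at most a simple pole at $y_0=2\pi ik$, for each integer $k\ne0$. Analytic continuation around $y_0$ gives
$$\big(\operatorname{Res}_{y_0}\varphi\big)\sum_{m,r}\lambda_{0,m,r}\,e^{my}\frac{(y-y_0)^r}{r!}=0 .$$
The exponential polynomial here is nonzero, because some $\lambda_{0,m,r}\ne0$. So the residue vanishes:
$$\sum_h\frac{(2\pi ik)^h}{h!}\sum_b\sigma_{b,h}\,\beta_b(2\pi ik)=0\qquad(k\ne0).$$
The inner sums are periodic in $k$, with period $qB!$. On each residue class we therefore have a polynomial in $k$ with infinitely many zeros. It follows that
$$\sum_b\sigma_{b,h}\,\beta_b(2\pi ik)=0\qquad\text{for all }h\text{ and all }k\in\mathbb Z. \tag{13}$$

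The definition of $\rho_b$ gives $\beta_b(y)=\frac1b\sum_xc_xe^{xy/b}\sum_{j=0}^{b-1}e^{-jy/b}$. Hence
$$\beta_b(2\pi ik)=\begin{cases}\gamma(k/b)&\text{if }b\mid k,\\ 0&\text{otherwise.}\end{cases}$$
By (1) and the periodicity of $\gamma$, there is a least integer $k_0\ge1$ with $\gamma(k_0)\ne0$. Fix $h$, suppose that some $\sigma_{b,h}$ is nonzero, and take the least such $b$. At $k=bk_0$, equation (13) reads $\sigma_{b,h}\gamma(k_0)=0$, a contradiction. So all $\sigma_{b,h}$ vanish.

**Step 4. One differential system.** Put $z=e^y$, so that $'=z\,d/dz$. Introduce unknown functions $Y_{\alpha,r}$ and $W_{b,\eta,j}$, where $\eta\in\frac1{qb}\mathbb Z\cap[0,1)$ and $0\le j\le s$. There are exactly $\nu$ of them. Consider the system
$$\begin{aligned}
W_{b,\eta,j}'&=\eta\,W_{b,\eta,j}+W_{b,\eta,j+1}\qquad(W_{b,\eta,s+1}:=0),\\
Y_{\alpha,r}'&=Y_{\alpha,r-1}\quad(r\ge1),\qquad\quad Y_{\alpha,0}'=0\quad(\alpha\ge1),\\
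Y_{0,0}'&=\frac z{z-1}\sum_{b,x}c_{b,x}\,z^{\lfloor x\rfloor}\,W_{b,\{x\},0},
\end{aligned} \tag{14}$$
where $\{x\}=x-\lfloor x\rfloor$. This system does not depend on $n$.

Its solutions continue along every path in $\mathbb C\setminus\{0,1\}$. Each $W_{b,\eta,j}$ is $z^\eta$ times a polynomial in $\log z$. The $Y_{\alpha,r}$ are obtained from these by multiplication by rational functions and repeated integration. Consequently there is a constant $c$, depending only on the system, such that every component of a solution, together with its first $\nu$ derivatives in $z$, is
$$O(|z|^{-c})\ \text{at }0,\qquad O(|z-1|^{-c})\ \text{at }1,\qquad O(|z|^c)\ \text{at }\infty \tag{15}$$
in sectors of bounded opening.

Let $\mathcal S$ be the space of functions
$$\sum_{\alpha,m,r}\lambda_{\alpha,m,r}\,z^m\,Y_{\alpha,r}+\sum_{b,x,j}\mu_{b,x,j}\,z^{\lfloor x\rfloor}\,W_{b,\{x\},j}, \tag{16}$$
where $(Y,W)$ runs through the germs of solutions of (14) at $z=2$. Then $\dim\mathcal S\le\nu$, and $\mathcal S$ is stable under monodromy. The exponents $m$ and $\lfloor x\rfloor$ in (16) lie in $[-N,N]$.

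Every $S_{b,h}(\log z)$ belongs to $\mathcal S$. To see this, take the $Y_{\alpha,r}$ of Step 2, take $W_{b,\eta,j}=e^{\eta y}y^{h-j}/(h-j)!$ for this $b$ and for $j\le h$, and set all other $W$ equal to zero. By (12), this is a solution of (14).

**Step 5. Orders at $0$, $1$ and $\infty$.** By Step 3, we can extend the $S_{b,h}$ to a basis of $\mathcal S$. Let $\Omega\ne0$ be the Wronskian of this basis with respect to $z$.

Monodromy multiplies $\Omega$ by constants, and $\Omega$ has at most power growth at $0,1,\infty$. Therefore
$$\Omega(z)=z^{\kappa_0}(z-1)^{\kappa_1}Q(z),$$
where $\kappa_0,\kappa_1\in\mathbb C$ and $Q$ is a polynomial with $Q(0)Q(1)\ne0$. From (11), (15) and (16), there is a constant $c'$ independent of $n$ such that
$$\operatorname{Re}\kappa_0\ge-\nu N-c',\qquad \operatorname{Re}\kappa_1\ge BTD-c',\qquad \operatorname{Re}(\kappa_0+\kappa_1)+\deg Q\le\nu N+c'.$$
Hence $BTD\le2\nu N+3c'$. Since $BTD\ge3\nu N$, this is impossible for large $n$. ∎

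## 5. Heights of the linear forms

Write $Q[x_0,\dots,x_j]$ for the divided difference of order $j$ of a polynomial $Q$. Repeated nodes are allowed. Put
$$\Lambda_D=\operatorname{lcm}(1,\dots,D),\qquad \delta_D=\gcd\big(D!,\ \Lambda_D^{\,s+1}\big).$$

**Lemma 8.** Let $Q(X)=\binom Xk$ with $0\le k<D$. Let $0\le j\le s+1$, and let $x_0,\dots,x_j$ be integers in $[-D,D]$. Then
$$\big|Q[x_0,\dots,x_j]\big|\le4^D,\qquad \delta_D\,Q[x_0,\dots,x_j]\in\mathbb Z .$$
Moreover, $\log\delta_D\le D\big(\log(s+1)+1+o(1)\big)$ as $D\to\infty$.

*Proof.* For complex $X$ with $|X|\le D+1$,
$$\Big|\binom Xk\Big|\le\binom{D+k}k\le4^D. \tag{17}$$
The divided difference equals $Q^{(j)}(x)/j!$ for some $x\in[-D,D]$. Cauchy's inequality now gives the size bound.

Since $D!\,Q\in\mathbb Z[X]$, the number $D!\,Q[x_0,\dots,x_j]$ is an integer.

Next, let $V$ be an integer-valued polynomial of degree less than $D$, and let $x\in\mathbb Z$. Write $V(X)=\sum_lv_l\binom{X-x}l$ with $v_l\in\mathbb Z$. Then
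$$\frac{V(X)-V(x)}{X-x}=\sum_{l\ge1}\frac{v_l}l\binom{X-x-1}{l-1},$$
so $\Lambda_D$ times this quotient is again integer-valued. Iterating gives $\Lambda_D^{\,j}\,Q[x_0,\dots,x_j]\in\mathbb Z$. The two integrality statements together show that $\delta_D\,Q[x_0,\dots,x_j]\in\mathbb Z$.

For the last assertion we use the prime number theorem. The primes $\ell\le D/(s+1)$ contribute to $\log\delta_D$ at most
$$(s+1)\,\pi\Big(\frac D{s+1}\Big)\log D=D+o(D).$$
Since $v_\ell(D!)\le D/(\ell-1)$, the remaining primes contribute at most
$$D\sum_{D/(s+1)<\ell\le D}\frac{\log\ell}{\ell-1}=D\log(s+1)+o(D).$$
This proves the lemma. ∎

Give $E$ the basis of tuples with a single nonzero component, which is either $P_0=\binom tk$ or $P_{b,h}=\binom{qbt}k$, with $0\le k<D$. Put
$$\Gamma=\big(12(s+1)\big)^D .$$

**Lemma 9.** For large $n$ there is a positive integer $\delta$, with $4^D\delta\le\Gamma$, such that the forms (5), (6) and (7), multiplied by $\delta$, have integer coefficients of absolute value at most $\Gamma$ in this basis.

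*Proof.* Let $V$ be a polynomial. Its Taylor coefficients are divided differences with all nodes equal. The polynomial part of $V(t)(t-x)^{-h-1}$ is $V[x,\dots,x,t]$, with $h+1$ copies of $x$. The $r$-th Taylor coefficient of this polynomial part at $m$ is
$$V[\underbrace{x,\dots,x}_{h+1},\underbrace{m,\dots,m}_{r+1}],$$
a divided difference of order $h+r+1\le s+1$.

All nodes that occur for the component $P_{b,h}$ lie in $X_b$. The substitution $X=qbt$ sends them to integers of absolute value at most $qBN\le D$, and multiplies a divided difference of order $j$ by $(qb)^j$.

Thus every coefficient is a sum of $O(n)$ terms. Each term is a divided difference as in Lemma 8, multiplied by a rational number from a finite set independent of $n$. Take $\delta$ to be $\delta_D$ times a common denominator of that set. The bounds follow from Lemma 8, because $4e<12$. ∎

## 6. The determinant: proof of Proposition 5

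Choose $K$ linearly independent constraints that span all the constraints. By Proposition 7, these and the $M$ forms $A_{0,m,r}$ are linearly independent. Put $H=K+M$. By (8), $H\le2N\nu$.

Multiply these $H$ forms by $\delta$, and list them as rows with the constraints first. We can choose $H$ basis vectors of $E$ so that the resulting square matrix $\mathcal A$ is nonsingular. By Lemma 9 and Hadamard's inequality, its determinant satisfies
$$\Delta\in\mathbb Z\setminus\{0\},\qquad |\Delta|\le(H\Gamma)^H. \tag{18}$$

Identify the $\mathbb K$-span of the chosen basis vectors with $\mathbb K^H$. The constraints cut out a subspace of dimension $M$ in it. Choose a matrix $U$ whose last $M$ columns $P^{(1)},\dots,P^{(M)}$ span this subspace. In case $(\infty)$, take $U$ orthogonal. In case $(p)$, take $U\in\mathrm{GL}_H(\mathbb Z_p)$, which is possible because the subspace meets $\mathbb Z_p^H$ in a direct summand.

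Put
$$\Phi_j(t)=\delta F_{P^{(j)}}(t)=\sum_{k\ge0}\phi_{j,k}t^k\qquad(1\le j\le M).$$
The matrix $\mathcal AU$ is block triangular. Hence, for the absolute value of $\mathbb K$,
$$|\Delta|_{\mathbb K}=|\Delta_1|_{\mathbb K}\,|\Delta_2|_{\mathbb K},$$
where $\Delta_1$ is the determinant of the upper left $K\times K$ block. By Lemma 6, the other factor is the determinant of Taylor coefficients
$$\Delta_2=\det\big([u^r]\Phi_j(m+u)\big)_{(m,r),\,j}.$$
By multilinearity,
$$\Delta_2=\sum_{k_1,\dots,k_M\ge0}\ \Big(\prod_{j=1}^M\phi_{j,k_j}\Big)\det\big([u^r](m+u)^{k_j}\big)_{(m,r),\,j}. \tag{19}$$
A term vanishes unless the $k_j$ are distinct. In that case $\sum_jk_j\ge M(M-1)/2$.

**Case $(\infty)$.** The rows of $\mathcal AU$ have Euclidean norm at most $H\Gamma$, so $|\Delta_1|\le(H\Gamma)^K$.

The circle $|t|=N-\frac1{2qB}$ is at distance at least $\frac1{2qB}$ from each set $\frac1{qb}\mathbb Z$. On this circle, $f_{b,h}(t)=O(n^2)$, by the growth hypothesis and Cauchy's inequality. The basis polynomials are at most $4^D$ there, by (17). The entries of $U$ are at most $1$ in absolute value. So, for large $n$,
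$$|\Phi_j(t)|\le O(n^3)\,4^D\delta\le\Gamma^2$$
on the circle.

By Lemma 6, $\Phi_j$ is holomorphic on the closed disc bounded by this circle, whose radius exceeds $3n$. Hence $|\phi_{j,k}|\le\Gamma^2(3n)^{-k}$.

We also have $0\le[u^r](m+u)^k\le(m+1)^k\le n^k$. Write $3^{-k}=2^{-k}(2/3)^k$ and use $\sum_{k\ge0}(2/3)^k=3$. Then (19) gives
$$|\Delta_2|\le M!\,\Gamma^{2M}\sum_{k_j\text{ distinct}}3^{-(k_1+\dots+k_M)}\le M!\,(3\Gamma^2)^M\,2^{-M(M-1)/2}.$$
Since $|\Delta|\ge1$, we obtain
$$\frac{\log2}2\,M^2\le2H\log\Gamma+O(n\log n). \tag{20}$$

**Case $(p)$.** The matrix $\mathcal AU$ has entries in $\mathbb Z_p$, so $|\Delta_1|_p\le1$.

Use the submultiplicative ultrametric norm $\|\sum a_kt^k\|=\sup_k|a_k|_pR^k$. We have $\|f_{b,h}\|\le\|f\|<\infty$. Since $|1/k!|_p\le p^k$, each basis polynomial has norm at most $(pR)^D$. With $c''=\max(1,\|f\|)$, it follows that
$$|\phi_{j,k}|_p\le c''(pR)^DR^{-k}.$$
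The determinants on the right of (19) are integers, so
$$|\Delta_2|_p\le\big(c''(pR)^D\big)^MR^{-M(M-1)/2}.$$
By (18), $|\Delta|_p\ge|\Delta|^{-1}\ge(H\Gamma)^{-H}$. Therefore
$$\frac{\log R}2\,M^2\le H\log\Gamma+MD\log(pR)+O(n\log n). \tag{21}$$

**Conclusion.** Recall that $M\le H$, that $\log\Gamma=D\log(12(s+1))$, and that $s\ge2$. Both (20) and (21) give
$$M^2\le C_0\,HD\log s+O(n\log n).$$
Here $C_0$ is effective. It is absolute in case $(\infty)$, and depends only on $p$ and $R$ in case $(p)$.

Now substitute
$$M=nT,\qquad H\le8n\nu,\qquad D=\frac{12n\nu}{BT}+O(1).$$
Dividing by $n^2$ and letting $n\to\infty$ gives
$$T^2\le\frac{96\,C_0\,\nu^2}{BT}\log s .$$
This is Proposition 5, with $C_1=96C_0$. Theorems 4 and 1 and Corollaries 2 and 3 follow. ∎
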